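\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\had}{had}
\DeclareMathOperator{\tp}{top}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}

\title{Shortcut Graphs for Minor-Free Metrics:\\
Steiner Point Removal with a Universal Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chang, Conroy, Le, Milenkovi\'c, Solomon, and Than proved that the distances among any set of terminals in a $K_r$-minor-free graph are approximated, with distortion $2^{O(r\log r)}$, by a minor whose only vertices are the terminals. For minors, some dependence on $r$ is unavoidable: there is a lower bound of $\Omega(\sqrt{\log r})$.

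We show that the dependence disappears if the output only has to be minor-free. There is an \emph{absolute} constant $\alpha_0$ such that every subset of a $K_r$-minor-free metric is approximated, with distortion $\alpha_0$, by a $K_{r^{O(1)}}$-minor-free graph on the same points. Thus Gupta's theorem that Steiner points save only a constant factor in trees extends to all excluded minors, with a single constant. The proof goes through a single-scale object that we call a \emph{shortcut graph}, and it uses shortcut partitions only for planar graphs.

We also prove that polynomial growth of the excluded clique is necessary. Distortion $\alpha$ can force every graph on the terminals, whether or not it is a minor of the input, to contain a clique minor of order $\widetilde\Omega(r^{1+\Omega(1/\alpha^2)})$.
\end{abstract}

\section{Introduction}

A common way to work with a weighted graph is to treat one distance scale at a time, replacing the graph by an unweighted one that records which vertices are close. The replacement should keep nearby vertices a few hops apart, and it should inherit the structure of the input.

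The \emph{shortcut partitions} of Chang, Conroy, Le, Milenkovi\'c, Solomon, and Than~\cite{CCLMST23,CCLMST24} achieve both goals. They divide a $K_r$-minor-free graph into connected clusters of diameter at most $1$, so that vertices at distance at most $1$ are $2^{O(r\log r)}$ hops apart once the clusters are contracted. We isolate the metric part of this guarantee. Throughout, graphs are finite, edge weights are positive, and $\delta_G$ denotes distance in $G$.

\begin{definition}
A \emph{$c$-shortcut graph} of an edge-weighted graph $G$ is an unweighted graph $N$ on $V(G)$ such that:
\begin{itemize}
\item \textnormal{[Length.]} every edge $uv$ of $N$ satisfies $\delta_G(u,v)\le c$;
\item \textnormal{[Low-hop.]} if $\delta_G(u,v)\le 1$, then $N$ has a $u$--$v$ path with at most $c$ edges.
\end{itemize}
\end{definition}

A shortcut partition gives a $K_r$-minor-free shortcut graph with $c=2^{O(r\log r)}$: choose a center in each cluster, attach the rest of the cluster to it as leaves, and join two centers when an edge of weight at most $1$ joins their clusters. Our first theorem makes $c$ independent of $r$.

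\begin{theorem}\label{thm:shortcut}
There is an absolute constant $c$ such that every edge-weighted $K_r$-minor-free graph has a $K_{r'}$-minor-free $c$-shortcut graph, where $r'=r^{O(1)}$.
\end{theorem}

\noindent\textbf{Remark.}
Without the requirement that $N$ exclude a minor, a constant $c$ is easy to obtain, even with few edges: place a star on each cluster of a sparse cover. But overlapping stars cross, and in a large planar grid their union can have arbitrarily large clique minors. The content of Theorem~\ref{thm:shortcut} is that both requirements can be met together.

\paragraph{Techniques.}
We use the graph minor structure theorem~\cite{RS03}, with the polynomial bounds of Gorsky, Seweryn, and Wiederrecht~\cite{GSW25}. As in~\cite{AG06,CFKL20}, we pass from planar graphs to surfaces, vortices, and clique-sums. The difficulty is that a short path may cross many handles, enter the vortices many times, and visit many bags. None of these numbers may affect the hop bound.

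Our plan is to add stars exactly where the structure can absorb their crossings. We call the center of such a star a \emph{hub}, and we take the stars from the sparse covers of Conroy and Filtser~\cite{CF25}. There are three steps.
\begin{itemize}
\item We planarize a surface graph by shortest paths that lead directly away from the paths already chosen. Apart from a few exceptional places, a short path meets at most two of them.
\item Once the surface part is clustered, each excursion of a short path between two vortex visits takes $O(1)$ hops. We show that all vertices this close to a vortex can be duplicated many times without creating a large clique minor. One hub can therefore replace the entire portion of the path between its first and last vortex visits.
\item Only a few clusters of the cover pass through any adhesion set. Their hubs can be added as apices to the bags below, which takes a short path to a single bag in two hops.
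\end{itemize}
The parameter $r$ affects the number of hubs, and never the number of hops.

\subsection{Steiner Point Removal Problem}

Let $K$ be a set of \emph{terminals} in an edge-weighted graph $G$. A \emph{Steiner-free emulator} with \emph{distortion} $\alpha$ is an edge-weighted graph $M$ with $V(M)=K$ such that
\[
\delta_G(t,t')\le\delta_M(t,t')\le\alpha\cdot\delta_G(t,t')\qquad\text{for all }t,t'\in K.
\]
Gupta~\cite{Gup01} proved that if $G$ is a tree, then $M$ can be a tree with distortion $8$. Chan, Xia, Konjevod, and Richa~\cite{CXKR06} observed that his tree is a minor of $G$, and showed that $8$ is optimal for minors. Since then, the \emph{Steiner point removal} (SPR) problem has usually been posed with the requirement that $M$ be a minor of $G$. This is a direct way to ensure that a minor-free input has a minor-free output.

Constant distortion was obtained for outerplanar graphs~\cite{BG08} and series-parallel graphs~\cite{HL22}, and then Chang et al.~\cite{CCLMST24} obtained $2^{O(r\log r)}$ for $K_r$-minor-free graphs. For general graphs, Filtser~\cite{Fil19} proved an $O(\log|K|)$ bound. Chandrasekaran, Chekuri, Chen, and Zhu~\cite{CCCZ26}, improving on Chen and Tan~\cite{CT24}, proved an $\Omega(\sqrt{\log|K|})$ lower bound. Their instance has $2|K|$ vertices, so minors of $K_r$-minor-free graphs need distortion $\Omega(\sqrt{\log r})$. This leaves open whether the growing distortion comes from the metrics themselves or from the restriction to minors.

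\begin{question}\label{q:main}
Is there a single constant $\alpha_0$ such that, for every $r$, terminal sets in $K_r$-minor-free graphs have Steiner-free emulators of distortion $\alpha_0$ that exclude a clique minor of order depending only on $r$?
\end{question}

The answer is yes, and the order of the clique is polynomial.

\begin{theorem}\label{thm:main}
There is an absolute constant $\alpha_0$ such that every set of terminals in an edge-weighted $K_r$-minor-free graph has a $K_{r'}$-minor-free Steiner-free emulator with distortion $\alpha_0$, where $r'=r^{O(1)}$.
\end{theorem}

To our knowledge, no bound independent of $r$ was known for any function $r'$ of $r$. Our emulator need not be a minor of $G$, and by the lower bound above it cannot always be one. We do not determine the optimal distortion for minors.

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:shortcut} and the next reduction, because subdividing edges preserves $K_r$-minor-freeness for $r\ge3$.

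\begin{theorem}\label{thm:reduction}
Let $\cF$ be a minor-closed class and let $c\ge1$. Suppose that every subdivision of $G$, with every choice of edge weights, has a $c$-shortcut graph in $\cF$. Then every set of terminals in $G$ has a Steiner-free emulator in $\cF$ with distortion $2^{O(c^2)}$.
\end{theorem}

We complement Theorem~\ref{thm:main} with a lower bound that applies to all emulators. Logarithms are to base $2$.

\begin{theorem}\label{thm:lower}
For infinitely many $r$ and every $1\le\alpha\le(\log r)/100$, there is an edge-weighted $K_r$-minor-free graph with a set of terminals such that every Steiner-free emulator with distortion $\alpha$ has a clique minor of order
\[
\Omega\!\left(r^{1+1/(200\alpha^2)}\big/\log^3 r\right).
\]
\end{theorem}

So for every constant $\alpha\ge\alpha_0$, the best possible $r'$ lies between $r^{1+\Omega(1)}$ and $r^{O(1)}$. If the emulator must exclude $K_r$ itself, then the distortion can be $\Omega(\sqrt{\log r/\log\log r})$, even without the restriction to minors.

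\subsection{Other Applications of Our Results}

\paragraph{Bounded treewidth.}
The construction also keeps the treewidth bounded.

\begin{corollary}\label{cor:tw}
Every set of terminals in an edge-weighted graph of treewidth $k\ge1$ has a Steiner-free emulator of treewidth $O(k^5)$ whose distortion is an absolute constant.
\end{corollary}

\paragraph{Removing edge weights.}
Weighted planar graphs with bounded edge weights are quasi-isometric to unweighted planar graphs; see~\cite{CCTZ25,Dav25}, which treat the more general case of string graphs. For all excluded minors, we obtain such a statement with universal constants.

\begin{corollary}\label{cor:qi}
Let $G$ be $K_r$-minor-free with all edge weights at most $1$. There is an unweighted $K_{r^{O(1)}}$-minor-free graph $N$ on $V(G)$ with $\delta_G/c\le\delta_N\le 2c\,\delta_G+c$, where $c$ is an absolute constant.
\end{corollary}

\paragraph{Organization.}
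Section~\ref{sec:reduction} proves Theorem~\ref{thm:reduction}. Section~\ref{sec:pieces} treats one piece of the structure theorem, and Section~\ref{sec:sums} combines the pieces to prove Theorem~\ref{thm:shortcut}. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:apps} proves the corollaries. For the upper bounds we assume that $G$ is connected, since components can be treated separately.

\section{Reduction to Shortcut Graphs}\label{sec:reduction}

The reductions of Filtser~\cite{Fil20} and of Chang et al.~\cite{CCLMST24} compute a partition at every scale. Both rely on contracting clusters of $G$, whereas a union of shortcut graphs from different scales need not be minor-free. We instead rescale each edge by its distance from the terminals, so that one shortcut graph serves every scale. This is a discrete version of the quasihyperbolic metric~\cite{GP76}.

\subsection{Algorithm}

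Assume $|K|\ge2$, and let $\mu$ be the smallest distance between two terminals. Subdivide $G$ until every edge $xy$ has weight $\ell(xy)\le\mu/2$. Define
\[
\rho(v)=\mu+\delta_G(v,K),\qquad
\ell'(xy)=\frac{\ell(xy)}{\min\{\rho(x),\rho(y)\}}\le\frac12 .
\]
Let $N\in\cF$ be a $c$-shortcut graph of $(G,\ell')$. Give each edge $xy$ of $N$ the weight
\[
w(xy)=c\,e^c\max\{\rho(x),\rho(y)\},
\]
and write $\delta_w$ for distance in $(N,w)$. Take a shortest-path forest of $(N,w)$ rooted at $K$, and let $\varphi(v)$ be the root of the tree containing $v$. Contract each tree into its root, and give each resulting edge $tt'$ the weight $\delta_G(t,t')$. The result $M$ belongs to $\cF$ and satisfies $\delta_M\ge\delta_G$ on $K$.

\subsection{Distortion Analysis}

The function $\rho$ is $1$-Lipschitz, so across an edge $xy$ it changes by a factor of at most $1+\ell'(xy)\le e^{\ell'(xy)}$. Hence along a path $P$ that starts at $u$ and has $\ell'(P)=a$, the value of $\rho$ stays within a factor $e^a$ of $\rho(u)$, and
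\begin{equation}\label{eq:conformal}
a\,e^{-a}\rho(u)\le\ell(P)\le a\,e^{a}\rho(u).
\end{equation}
By the length property, $w(xy)\ge\delta_G(x,y)$ for every edge of $N$. Thus $\delta_w\ge\delta_G$. Put $\kappa=c^2e^{c+c^2}$ and $\lambda=2e\kappa$.

\begin{claim}\label{clm:toterminal}
For every vertex $v$ and terminal $t$, we have $\delta_w(v,t)\le\lambda\,(\delta_G(v,t)+\mu)$.
\end{claim}

\begin{proof}
Suppose first that $u$ and $u'$ are at $\ell'$-distance at most $1$. They are joined in $N$ by a path with at most $c$ edges. Its vertices are within $\ell'$-distance $c^2$ of $u$, so $\delta_w(u,u')\le\kappa\rho(u)$.

Now cut a shortest $v$--$t$ path of $(G,\ell)$ greedily into subpaths of $\ell'$-length at most $1$, with consecutive subpaths sharing an endpoint. Each subpath except the last has $\ell'$-length more than $1/2$. If such a subpath $P$ starts at $u$, then $\rho(u)\le2e\,\ell(P)$ by~\eqref{eq:conformal}. The last subpath starts at a vertex $u$ with $\rho(u)\le e\rho(t)=e\mu$. Summing gives $\delta_w(v,t)\le\kappa\,(2e\,\delta_G(v,t)+e\mu)$.
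\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Claim~\ref{clm:toterminal} gives $\delta_G(v,\varphi(v))\le\delta_w(v,K)\le\lambda\rho(v)$. So every edge $xy$ of $N$ satisfies
\[
\delta_G(\varphi(x),\varphi(y))\le\lambda\rho(x)+w(xy)+\lambda\rho(y)\le(2\lambda+1)\,w(xy).
\]
For distinct terminals $t,t'$, the claim also gives $\delta_w(t,t')\le2\lambda\,\delta_G(t,t')$. Applying $\varphi$ to a shortest path of $(N,w)$ shows that $\delta_M(t,t')\le2\lambda(2\lambda+1)\,\delta_G(t,t')$.
\end{proof}

\section{Shortcuts in Almost-Embeddable Graphs}\label{sec:pieces}

Write $\had(H)$ for the order of a largest clique minor of $H$. The \emph{cluster graph} of a partition into connected clusters is obtained by contracting each cluster. The \emph{strong diameter} of a cluster is the diameter of the subgraph it induces. A vertex is \emph{universal} if it is adjacent to all other vertices. In a tree decomposition, an \emph{adhesion set} is the intersection of two adjacent bags. The \emph{torso} of a bag is the subgraph it induces, with each of its adhesion sets made into a clique.

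\begin{definition}\label{def:almost}
A graph $J$ is \emph{$h$-almost-embeddable} if there is a set $A$ of at most $h$ \emph{apices} such that $J-A=G_0\cup G_1\cup\dots\cup G_p$, where $p\le h$ and the following hold.
\begin{itemize}
\item \textnormal{[Surface.]} $G_0$ is drawn without crossings in a surface of Euler genus at most $h$.
\item \textnormal{[Discs.]} There are pairwise disjoint closed discs $D_1,\dots,D_p$ in the surface. The disc $D_i$ meets the drawing exactly in $V(G_0)\cap V(G_i)$, and these \emph{boundary vertices} lie on $\partial D_i$.
\item \textnormal{[Vortices.]} The \emph{vortices} $G_1,\dots,G_p$ are pairwise disjoint. The boundary vertices of $G_i$ can be listed as $x_1,\dots,x_m$ in order around $D_i$ so that $G_i$ has a path decomposition $(V_1,\dots,V_m)$ with $x_j\in V_j$ and $|V_j|\le h$.
\end{itemize}
\end{definition}

The upper bound uses four known results. The first is the case $r=5$ of the shortcut partition theorem, applied to each component.

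\begin{theorem}[{\cite[Theorem 1.2]{CCLMST24}}]\label{thm:planar}
There is an integer $b$ such that every edge-weighted planar graph has a partition into clusters of strong diameter at most $1$, in which the clusters of any two vertices at distance at most $1$ are at most $b$ hops apart in the cluster graph.
\end{theorem}

\begin{theorem}[\cite{CF25}]\label{thm:cover}
For every edge-weighted $K_r$-minor-free graph $G$ and every $R>0$, there is a family $\cX$ of vertex sets such that each set has diameter at most $9R$ in $\delta_G$, each ball of radius $R$ lies in some set, and each vertex lies in at most $s=O(r^4)$ sets.
\end{theorem}

\begin{theorem}[\cite{RS03,GSW25}]\label{thm:structure}
Every $K_r$-minor-free graph has a tree decomposition whose torsos are $h$-almost-embeddable, where $h=r^{O(1)}$.
\end{theorem}

\begin{theorem}[\cite{JW13}]\label{thm:jw}
Every $h$-almost-embeddable graph $J$ has $\had(J)=O(h^{3/2})$.
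\end{theorem}

From now on we fix the absolute constants
\[
f=3b+6,\qquad R=2f+2 .
\]

\subsection{Surfaces}

It is standard to planarize a surface graph by fundamental cycles of a shortest-path tree; see, for example,~\cite{Epp03}. A short path could meet all of these cycles. To prevent this, we recompute the shortest paths after each cycle is added.

\begin{lemma}\label{lem:surface}
Let $G_0$ be an edge-weighted graph drawn in a surface $\Sigma$ of Euler genus at most $g$. There are a partition of $G_0$ into clusters of strong diameter at most $1$ and a set $Z$ of at most $g(2g+1)$ vertices with the following property. For every path $P$ of length at most $1$, either some vertex of $P$ is within distance $1$ of $Z$, or the clusters of the ends of $P$ are at most $f$ hops apart.
\end{lemma}

\begin{proof}
Euler genus is additive over components~\cite{MT01}, so at most $g$ components are nonplanar. Theorem~\ref{thm:planar} handles the others. It therefore suffices to treat a connected graph, with $|Z|\le2g+1$.

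\medskip\noindent\textbf{Planarization.}
We construct connected subgraphs $\Gamma_0\subset\Gamma_1\subset\cdots$, where $\Gamma_0$ is a single vertex. Suppose that some cycle of $G_0$ has a class in $H_1(\Sigma;\mathbb Z_2)$ outside the span of the cycles of $\Gamma_{i-1}$. Take a shortest-path forest $F$ rooted at $V(\Gamma_{i-1})$, and let $F_x$ be the path in $F$ from $x$ to its root. The graph $\Gamma_{i-1}\cup F$ is connected and spanning, and it has the same cycles as $\Gamma_{i-1}$. So the cycle space of $G_0$ is generated by the cycles of the graphs $\Gamma_{i-1}\cup F_x\cup F_y\cup\{xy\}$, where $xy$ ranges over the remaining edges. One of these graphs has a larger homology span than $\Gamma_{i-1}$. Let it be $\Gamma_i$.

The vertices added at stage $i$ form at most two disjoint shortest paths, namely $F_x-V(\Gamma_{i-1})$ and $F_y-V(\Gamma_{i-1}\cup F_x)$. Call them the \emph{strands} of stage $i$. Put the roots of $F_x$ and $F_y$ into $Z$, along with the vertex of $\Gamma_0$. Since $\dim H_1(\Sigma;\mathbb Z_2)\le g$, the process ends within $g$ stages with a subgraph $\Gamma$, and $|Z|\le2g+1$.

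Every component $Q$ of $G_0-V(\Gamma)$ is planar. Indeed, let $C,C'$ be cycles of $Q$, possibly equal. Then $C'$ is homologous to a sum of cycles of $\Gamma$, all disjoint from $C$, so the mod-$2$ intersection number of $C$ and $C'$ is zero. Cap the boundary circles of a regular neighborhood of $Q$ with discs. The homology of the resulting closed surface is generated by cycles of $Q$, so its intersection form vanishes. That surface is therefore a sphere.

\medskip\noindent\textbf{Clusters.}
Partition $G_0-V(\Gamma)$ by Theorem~\ref{thm:planar}. Partition each strand according to the integer part of the distance from its first vertex. All clusters have strong diameter at most $1$. Since a strand is a shortest path, two of its vertices at distance at most $1$ lie in equal or adjacent clusters.

\medskip\noindent\textbf{Hops.}
If $P$ avoids $\Gamma$, then $b$ hops suffice. Otherwise let $i$ be the last stage at which a vertex $z$ of $P$ was added. If $i=0$, then $z\in Z$. If $i\ge1$ and $P$ meets $\Gamma_{i-1}$, then $z$ is within distance $1$ of $\Gamma_{i-1}$. It is then within distance $1$ of its root in the forest of stage $i$, and this root belongs to $Z$.

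In the remaining case, $P$ meets $\Gamma$ only in the strands of stage $i$. Take the first strand that $P$ meets, and jump from the first to the last vertex of $P$ on it. The rest of $P$ avoids this strand. If it meets the other strand, make a second such jump. Each jump costs at most one hop. What remains consists of at most three subpaths in $G_0-V(\Gamma)$ and at most four connecting edges. The total is at most $3b+6$.
\end{proof}

\subsection{Vortices}

The next lemma allows overlapping hubs near the vortices. The sets in $\cY$ may be arbitrarily large and may meet several vortices. Joret and Wood~\cite[Section 4]{JW13} duplicate vertices inside vortices in order to construct large clique minors. We use the same operation to bound clique minors.

\begin{lemma}\label{lem:vortex}
Let $H$ be $h$-almost-embeddable without apices. Let $W$ be the set of vertices in its vortices, and let $U$ be the set of vertices within $d$ hops of $W$. Let $\cY$ be a family of connected subsets of $U$, with each vertex in at most $s$ of them. For each $Y\in\cY$, add a new vertex adjacent to all of $Y$. The resulting graph $H^+$ is a minor of an $h'$-almost-embeddable graph, where $h'=(s+1)(h+d)+1$.
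\end{lemma}

\begin{proof}
\textbf{From hubs to copies.}
Form $H^*$ from $H$ by replacing each $z\in U$ with a clique of copies $z^0,\dots,z^s$. For an edge $zz'$ inside $U$, join every copy of $z$ to every copy of $z'$. For an edge $zy$ with $z\in U$ and $y\notin U$, join $z^0$ to $y$.

Give the sets of $\cY$ that contain $z$ distinct copies among $z^1,\dots,z^s$. The copies given to $Y$ form a connected set, adjacent to $z^0$ for every $z\in Y$. Contracting these sets shows that $H^+$ is a minor of $H^*$. It remains to find an almost-embeddable graph that has $H^*$ as a minor.

\medskip\noindent\textbf{Enlarging the discs.}
Use the notation of Definition~\ref{def:almost} for $H$. Take a breadth-first forest $F$ that is rooted at $W$ and spans $U$. Each of its edges has an end outside $W$, and so lies in $G_0$. Thus every nontrivial tree is rooted at a boundary vertex.

Fix a vortex $G_i$ with boundary vertices $x_1,\dots,x_m$, and let $T_j$ be the tree rooted at $x_j$. It has depth at most $d$. A thin regular neighborhood of $D_i\cup T_1\cup\dots\cup T_m$ is a disc $D_i'$. Choose these discs pairwise disjoint, and thin enough that they meet the rest of the drawing only in short end segments of edges of $G_0-E(F)$.

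Each such segment runs from a vertex $z\in U$ to a point of $\partial D_i'$, which we call a \emph{port} of $z$. Give every vertex $z$ of the trees one additional \emph{dummy port} on $\partial D_i'$, next to $z$. The boundary of $D_i'$ follows the contours of $T_1,\dots,T_m$ in turn. Starting just before $T_1$, we obtain a linear order of the ports in which
\begin{enumerate}
\item[(a)] the ports of $T_1$ come first, then those of $T_2$, and so on;
\item[(b)] for each $z$, the ports of $z$ and its descendants are consecutive.
\end{enumerate}

\noindent\textbf{The new surface graph.}
Erase the drawing inside the discs $D_i'$. An edge $zz'$ of $G_0-E(F)$ with both ends in $U$ leaves an arc between two ports. Replace it with $(s+1)^2$ disjoint parallel arcs, one for each pair of copies of $z$ and $z'$. Each of the two ports is thereby replaced by a consecutive block of ports, so (a) and (b) still hold. An edge with exactly one end in $U$ keeps its single arc. Make every port a vertex. The resulting graph is drawn without crossings and meets the discs exactly in the ports.

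\medskip\noindent\textbf{The new vortices.}
The vortex in $D_i'$ contains its ports and all copies of the vertices of $G_i\cup T_1\cup\dots\cup T_m$. It contains the cliques of copies, and the edges of $H^*$ that come from edges of $G_i$ or of the trees. Join each port to the copy for which its arc was drawn, and join the dummy port of $z$ to $z^0$. Contracting these last edges in all vortices turns the whole graph into $H^*$.

For a port $y$ of a vertex $z\in T_j$, define the bag of $y$ to consist of $y$, all copies of the vertices of $V_j$, and all copies of the vertices on the $z$--$x_j$ path in $T_j$. Since $x_j\in V_j$, the bag has at most $h'$ vertices. Because of the dummy ports, the bags cover all vertices and edges of the new vortex. A port occurs in one bag. A copy of a vertex of $G_i$ occurs in consecutive bags by (a) and the original path decomposition. A copy of a non-root tree vertex occurs in consecutive bags by (b). So the bags form the required path decomposition. The surface and the number of vortices are unchanged.
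\end{proof}

\subsection{Construction for One Torso}

Fix a connected edge-weighted $K_r$-minor-free graph $G$, and a tree decomposition $(B_t:t\in V(T))$ from Theorem~\ref{thm:structure}. Fix a cover $\cX$ from Theorem~\ref{thm:cover} for our constant $R$. Replace each set of $\cX$ by the vertex sets of the components it induces. Balls are connected, so the guarantees are preserved, and now every set of $\cX$ is connected in $G$.

It is convenient to allow auxiliary nodes for the moment.

\begin{definition}
An \emph{$a$-scaffold} for $B\subseteq V(G)$ is an unweighted graph $N$, with a \emph{position} map $\pi:V(N)\to V(G)$ and an \emph{entry} map $\iota:B\to V(N)$, such that:
\begin{itemize}
\item \textnormal{[Entry.]} for every $v\in B$, the position of $\iota(v)$ is within distance $1$ of $v$;
\item \textnormal{[Low-hop.]} if $u,v\in B$ and $\delta_G(u,v)\le1$, then $N$ has a walk from $\iota(u)$ to $\iota(v)$ with at most $a$ edges, all of whose nodes are positioned within distance $a$ of $u$.
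\end{itemize}
All distances here are measured in $G$.
\end{definition}

\begin{lemma}\label{lem:torso}
Every bag $B_t$ has a $9R$-scaffold $(N_t,\pi_t,\iota_t)$ with $\had(N_t)=r^{O(1)}$, such that $\iota_t$ maps each clique of the torso to a clique of $N_t$.
\end{lemma}

\begin{proof}
Let $J$ be the torso, and give each of its edges $xy$ the weight $\delta_G(x,y)$. Then $\delta_J=\delta_G$ on $B_t$, because every excursion of a path outside $B_t$ has both ends in one adhesion set. Write $J-A=G_0\cup\dots\cup G_p$ as in Definition~\ref{def:almost}, and let $W$ be the set of vortex vertices.

\medskip\noindent\textbf{Construction.}
Let $G_0^-$ be $G_0$ without its edges of weight more than $1$. Apply Lemma~\ref{lem:surface} to $G_0^-$, obtaining clusters and a set $Z$. Write $[x]$ for the cluster of $x$.

Define a graph $H$ with one node for each cluster and one node for each vertex of $W$. A boundary vertex $x$ is thus represented twice, by $x$ and by $[x]$. The edges of $H$ are those of the cluster graph of all of $G_0$, those of the vortices, and an edge $x[x]$ for each boundary vertex $x$. Position each cluster at one of its vertices, and each vertex of $W$ at itself.

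The graph $H$ is $h$-almost-embeddable without apices, with the same vortices. To see this, shrink each disc, move its vortex onto pendant copies of the boundary vertices, and contract the clusters in the surface.

Let $U$ be the set of nodes within $f+1$ hops of $W$ in $H$. We obtain $N_t$ in three steps.
\begin{enumerate}
\item For each $X\in\cX$, consider the subgraph of $H$ induced by the nodes of $U$ that are positioned in $X$. For each component $Y$ of this subgraph, add a hub adjacent to all of $Y$. Position the hub at any vertex of $X$.
\item Contract each edge $x[x]$, keeping the position of $[x]$.
\item For each $z\in A\cup Z$, add a universal node positioned at $z$.
\end{enumerate}
Each node lies in at most $s$ of the sets $Y$. By Lemma~\ref{lem:vortex} and Theorem~\ref{thm:jw}, the graph after step~1 has clique minors of order at most $r^{O(1)}$. Step~2 takes a minor, and step~3 adds $O(h^2)$ nodes. Hence $\had(N_t)=r^{O(1)}$.

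Let $\iota_t(v)$ be $[v]$ for $v\in V(G_0)$, the node $v$ for $v\in W\setminus V(G_0)$, and the universal node at $v$ for $v\in A$. The entry property holds. The ends of every edge of $J$ are mapped to equal or adjacent nodes, so cliques are mapped to cliques.

\medskip\noindent\textbf{Low-hop property.}
Let $P$ be a $u$--$v$ path in $J$ of length at most $1$. If a vertex of $P$ is within distance $1$ of some $z\in A\cup Z$, use the walk through the universal node at $z$.

Assume otherwise. Consider a subpath of $P$ that lies in $G_0$, with ends $x$ and $x'$. It lies in $G_0^-$, so by Lemma~\ref{lem:surface} there is a path of at most $f$ hops from $[x]$ to $[x']$ in the cluster graph of $G_0^-$. Call this a \emph{surface route}. Clusters have diameter at most $1$, and edges of $G_0^-$ have weight at most $1$. So the nodes of a surface route are positioned within distance $2f+1$ of $x$, and hence within distance $R$ of $u$.

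If $P$ avoids $W$, one surface route suffices. Otherwise let $y$ and $y'$ be the first and last vertices of $P$ in $W$. Choose $X\in\cX$ containing the ball of radius $R$ around $u$. Cut the subpath from $y$ to $y'$ at every vertex of $W$. Each piece is either a vortex edge or a path in $G_0$ between two boundary vertices $x,x'$. Replace each piece of the second kind by the edge $x[x]$, a surface route, and the edge $[x']x'$.

This gives a $y$--$y'$ walk in $H$ whose nodes all lie in $U$ and are all positioned in $X$. The walk may have many edges, but it shows that $y$ and $y'$ lie in one component $Y$ in step~1. So $\iota_t(y)$ and $\iota_t(y')$ are adjacent to a common hub, which is positioned within distance $9R$ of $u$.

The subpaths of $P$ from $u$ to $y$ and from $y'$ to $v$ are each trivial or contained in $G_0$. Their surface routes and the two edges at the hub form a walk with at most $2f+2=R$ edges, as required.
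\end{proof}

\section{Shortcut Graphs from Clique-Sums}\label{sec:sums}

We keep the notation of the previous section. Root $T$. For a node $t$ with parent $t^-$, let $S_t=B_t\cap B_{t^-}$; at the root let $S_t=\emptyset$. Each $S_t$ is a clique in a torso, so $|S_t|=r^{O(1)}$ by Theorem~\ref{thm:jw}.

For a connected set $X\subseteq V(G)$, the nodes whose bags meet $X$ form a subtree $T_X$. Let $\tp(X)$ be its highest node, and write $\tp(v)$ when $X=\{v\}$. The set $X$ meets $S_t$ for every $t\in T_X$ other than $\tp(X)$, because $S_t$ separates $B_t\setminus S_t$ from $B_{t^-}\setminus S_t$.

\subsection{Construction}

Take the scaffolds $N_t$ of Lemma~\ref{lem:torso} on pairwise disjoint node sets. For each $X\in\cX$ and each child $d$ of $\tp(X)$ in $T_X$, create a hub $\eta_{X,d}$, positioned at any vertex of $X$. This hub is \emph{present} at $d$ and at every descendant of $d$ in $T_X$. It is not present at $\tp(X)$. This matters, since arbitrarily many sets can have the same top.

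Let $A_t$ consist of the hubs present at $t$ and the nodes of $\iota_{t^-}(S_t)$; at the root, $A_t=\emptyset$. Form $N_t^+$ by adding the nodes of $A_t$ to $N_t$ as universal nodes. Finally, define
\[
\widehat N=\bigcup_{t\in V(T)}N_t^+,\qquad \iota(v)=\iota_{\tp(v)}(v).
\]
Every node keeps its position.

\subsection{Analysis}

\begin{claim}\label{clm:minor}
$\had(\widehat N)=r^{O(1)}$.
\end{claim}

\begin{proof}
Each set $X$ has at most one hub present at $t$, and it has one only if it meets $S_t$. Hence $|A_t|\le(s+1)|S_t|$, and $\had(N_t^+)\le\had(N_t)+|A_t|=r^{O(1)}$.

For each node of $\widehat N$, the indices $t$ of the graphs $N_t^+$ containing it form a subtree of $T$. The nodes shared by $N_t^+$ and $N_{t^-}^+$ are those of $\iota_{t^-}(S_t)$ and the hubs present at both $t$ and $t^-$. They form a clique in $N_t^+$, where all of them are universal. They also form a clique in $N_{t^-}^+$: the hubs are universal there, and $\iota_{t^-}(S_t)$ is a clique by Lemma~\ref{lem:torso}. Thus $\widehat N$ is a clique-sum of the graphs $N_t^+$, and $\had(\widehat N)=\max_t\had(N_t^+)$.
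\end{proof}

\begin{claim}\label{clm:scaffold}
$\widehat N$ is a $(9R+4)$-scaffold for $V(G)$.
\end{claim}

\begin{proof}
The entry property is inherited. Let $P$ be a $u$--$v$ path in $G$ of length at most $1$. Choose $X\in\cX$ containing $P$, and let $t=\tp(X)$. Every hub $\eta_{X,d}$ is positioned within distance $9R$ of $u$.

If $u\in B_t$, then $\tp(u)=t$, and so $\iota(u)=\iota_t(u)$. Otherwise, all bags containing $u$ lie in the subtree of one child $d$ of $t$. In that case $\eta_{X,d}$ is present at $\tp(u)$, so it is adjacent to $\iota(u)$. The same alternatives hold for $v$.

If $P$ avoids $B_t$, then $u$ and $v$ determine the same child $d$, and we use the walk $\iota(u),\eta_{X,d},\iota(v)$.

Otherwise let $x$ and $x'$ be the first and last vertices of $P$ in $B_t$. If $u\ne x$, then $x\in S_d$ for the child $d$ determined by $u$. Both $\eta_{X,d}$ and $\iota_t(x)$ then belong to $A_d$, so $\iota(u),\eta_{X,d},\iota_t(x)$ is a walk. In the same way, $\iota(v)$ reaches $\iota_t(x')$ in at most two hops. Since $\delta_G(x,x')\le1$, Lemma~\ref{lem:torso} joins $\iota_t(x)$ to $\iota_t(x')$ by at most $9R$ edges, through nodes positioned within distance $9R+1$ of $u$. Concatenate the three walks.
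\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shortcut}]
Put $a=9R+4$. Add each $v\in V(G)$ to $\widehat N$ as a new leaf, adjacent to $\iota(v)$ and positioned at $v$. Delete every edge whose ends are positioned more than $2a$ apart. By Claim~\ref{clm:scaffold}, any two vertices of $G$ at distance at most $1$ are still joined by a walk with at most $a+2$ edges.

Delete the nodes more than $a+1$ hops from $V(G)$; this leaves these walks intact. Take a breadth-first forest rooted at $V(G)$, and contract each tree into its root. The resulting graph $N$ has vertex set $V(G)$. Each of its edges comes from a path with at most $2a+3$ edges, so its ends are at distance at most $c=2a(2a+3)$ in $G$. Thus $N$ is a $c$-shortcut graph, and $c$ depends only on $b$. We have only added leaves and taken a minor, so $\had(N)=r^{O(1)}$ by Claim~\ref{clm:minor}.
\end{proof}

\section{Lower Bound}\label{sec:lower}

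We prove Theorem~\ref{thm:lower}. The starting point is the instance of Chen and Tan~\cite{CT24}: a cubic graph of large girth with pendant terminals. Counting paths, in the spirit of~\cite{CT24,CCCZ26}, shows that any emulator has many edges. By itself this gives only a small clique minor. We therefore attach a sparse switching network that every emulator must preserve, and use it to assemble those edges into a large clique minor.

\subsection{Construction}

For infinitely many $n$, there is a cubic graph $H$ with $n$ vertices and girth at least $(\log n)/10$~\cite{ES63}. Take $n$ large, and give the edges of $H$ weight $1$. For $1\le\alpha\le(\log n)/100$, put
\[
\mu=\left\lfloor\frac{\log n}{50\alpha}\right\rfloor\ge\frac{\log n}{100\alpha}\ge1 .
\]
Attach a new vertex $t_x$ to each $x\in V(H)$ by an edge of weight $\mu$.

Take a sorting network on $n$ wires of depth $O(\log^2n)$~\cite{Bat68}. View it as a layered graph, in which each comparator is a $K_{2,2}$ and each idle wire is an edge. Any bijection from inputs to outputs is realized by vertex-disjoint paths. Join the outputs in a path. Join the vertices $t_x$ to distinct inputs, and call the edge at $t_x$ the \emph{tail} of $x$. Let $\Pi$ consist of the layered graph, the output path, and the tails. It has $O(n\log^2n)$ edges. By routing each class of a partition to consecutive outputs, we obtain the following property.
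\begin{quote}
[Switching.] For every partition of $V(H)$, there are vertex-disjoint connected subgraphs of $\Pi$, one for each class, each containing the tails of its class.
\end{quote}

Give each edge of $\Pi$ weight $10\alpha\mu$, and subdivide it into edges of weight at most $1/(2\alpha)$. This completes $G$. The terminals are all vertices of the subdivided $\Pi$, including the vertices $t_x$. Since $G$ is a subdivision of a graph with $O(n\log^2 n)$ edges, it is $K_r$-minor-free for some $r=\Theta(\sqrt n\log n)$ that depends only on $n$. For large $n$ we have $r\le n$, so the range of $\alpha$ above includes the one in the theorem.

\subsection{Analysis}

Let $M$ be a Steiner-free emulator with distortion $\alpha$. Define a graph $D$ on $V(H)$ by joining distinct $x,y$ when $\delta_H(x,y)\le3\alpha\mu$ and $M$ has an edge between the subdivided tails of $x$ and $y$. The maximum degree of $D$ is at most $3\cdot2^{3\alpha\mu}\le3n^{0.06}$. Let $m=|E(D)|$.

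\begin{claim}\label{clm:edges}
$m\ge n^{1+1/(200\alpha^2)}/\log^2n$.
\end{claim}

\begin{proof}
For each edge $xy$ of $D$, fix a shortest $x$--$y$ path $Q_{xy}$ in $H$. Let $P$ be a path with $\mu$ edges in $H$, from $u$ to $v$. Since $\delta_G(t_u,t_v)\le3\mu$, the emulator has a $t_u$--$t_v$ path of length at most $3\alpha\mu$. Replace its edges by shortest paths of $G$. The resulting walk has length at most $3\alpha\mu$, which is too short to traverse a whole tail. So it stays within $H$, the pendant edges, and the tails.

It follows that every vertex of the emulator path lies on a tail, and that a step from the tail of $x$ to the tail of $y\ne x$ has length at least $2\mu+\delta_H(x,y)$. These steps form a $u$--$v$ walk in $D$ with at most $2\alpha$ edges. The corresponding paths $Q_{xy}$ have total length at most $3\alpha\mu$.

Together with $P$, these paths form a connected subgraph with at most $4\alpha\mu$ edges. This is less than the girth, so the subgraph is a tree. The paths $Q_{xy}$ therefore cover $P$, and one of them shares with $P$ a subpath with $j=\lceil\mu/(2\alpha)\rceil$ edges.

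There are $3n\,2^{\mu-1}$ oriented paths with $\mu$ edges in $H$. Each $Q_{xy}$ has at most $6\alpha\mu$ oriented subpaths with $j$ edges, and each of these extends to at most $\mu\,2^{\mu-j}$ oriented paths with $\mu$ edges. Hence
\[
m\ge\frac{3n\,2^{\mu-1}}{6\alpha\mu^2\,2^{\mu-j}}=\frac{n\,2^j}{4\alpha\mu^2}.
\]
Finally, $j\ge(\log n)/(200\alpha^2)$ and $4\alpha\mu^2\le\log^2n$.
\end{proof}

\begin{claim}\label{clm:quotient}
For every partition of $V(H)$, the simple graph obtained from $D$ by identifying each class to one vertex is a minor of $M$.
\end{claim}

\begin{proof}
Take the subgraphs given by the switching property, with their subdivisions. A path in $G$ between two of them traverses a whole edge of $\Pi$ or two pendant edges. So they are at distance at least $2$ from each other.

In each subgraph, replace every subdivision edge by a shortest path of $M$ between its ends. These paths have length at most $1/2$. We obtain a connected subgraph of $M$ that contains all vertices of the original subgraph and lies within distance $1/2$ of it in $G$. The new subgraphs are therefore disjoint. Each contains the vertices of the tails of its class, so they are the branch sets of the required minor.
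\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Color $V(D)$ independently and uniformly with $q=\lceil4\sqrt m\rceil$ colors. Call an edge \emph{good} if its ends have different colors and no other edge receives the same unordered pair of colors. A given edge fails to be good with probability at most
\[
\frac1q+\frac{6n^{0.06}}{q}+\frac{2m}{q^2}\le\frac12
\]
for large $n$. The three terms account for the edge itself, the edges sharing an end with it, and the edges disjoint from it. So some coloring has at least $m/2$ good edges.

By Claim~\ref{clm:quotient}, $M$ has a minor with at most $q$ vertices and at least $m/2$ edges. A graph of average degree $k\ge2$ has a clique minor of order $\Omega(k/\sqrt{\log k})$~\cite{Kos84,Tho84}. With Claim~\ref{clm:edges} and $r=\Theta(\sqrt n\log n)$, this gives
\[
\had(M)=\Omega\!\left(\sqrt{\frac{m}{\log n}}\right)
=\Omega\!\left(\frac{n^{1/2+1/(400\alpha^2)}}{\log^{3/2}n}\right)
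=\Omega\!\left(\frac{r^{1+1/(200\alpha^2)}}{\log^3r}\right).\qedhere
\]
\end{proof}

\section{Other Applications}\label{sec:apps}

\begin{proof}[Proof of Corollary~\ref{cor:tw}]
A graph of treewidth $k$ excludes $K_{k+2}$, so Theorem~\ref{thm:cover} applies with $s=O(k^4)$. Run the construction of Section~\ref{sec:sums} on a tree decomposition of width $k$. In place of Lemma~\ref{lem:torso}, let $N_t$ be a complete graph on a copy of $B_t$, with the natural positions and entries. Then $\widehat N$ is a clique-sum of graphs with at most $(k+1)(s+2)$ nodes. So the shortcut graph has treewidth $O(k^5)$. Subdividing edges does not increase treewidth, and Theorem~\ref{thm:reduction} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qi}]
Let $N$ be given by Theorem~\ref{thm:shortcut}. The length property gives $\delta_G\le c\,\delta_N$. For the other inequality, cut a shortest $u$--$v$ path greedily into subpaths of length at most $1$. Any two consecutive subpaths have total length more than $1$, so there are at most $2\delta_G(u,v)+1$ of them. Each costs at most $c$ hops in $N$.
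\end{proof}

\small
\begin{thebibliography}{CCLMST24}

\bibitem[AG06]{AG06} I.~Abraham and C.~Gavoille. Object location using path separators. In \emph{PODC}, 2006.

\bibitem[Bat68]{Bat68} K.~E. Batcher. Sorting networks and their applications. In \emph{AFIPS Spring Joint Computer Conference}, 1968.

\bibitem[BG08]{BG08} A.~Basu and A.~Gupta. Steiner point removal in graph metrics. Manuscript, 2008.

\bibitem[CCCZ26]{CCCZ26} K.~Chandrasekaran, C.~Chekuri, Q.~Chen, and W.~Zhu. Improved lower bound for Steiner point removal. arXiv:2610.00177, 2026.

\bibitem[CCLMST23]{CCLMST23} H.-C. Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than. Covering planar metrics (and beyond): $O(1)$ trees suffice. In \emph{FOCS}, 2023.

\bibitem[CCLMST24]{CCLMST24} H.-C. Chang, J.~Conroy, H.~Le, L.~Milenkovi\'c, S.~Solomon, and C.~Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. In \emph{SODA}, 2024. arXiv:2308.00555.

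\bibitem[CCTZ25]{CCTZ25} H.-C. Chang, J.~Conroy, Z.~Tan, and D.~W. Zheng. $O(1)$-distortion planar emulators for string graphs. Preprint, 2025.

\bibitem[CF25]{CF25} J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: Optimal padded decompositions for minor-free graphs. In \emph{STOC}, 2025. arXiv:2504.00278.

\bibitem[CFKL20]{CFKL20} V.~Cohen-Addad, A.~Filtser, P.~N. Klein, and H.~Le. On light spanners, low-treewidth embeddings and efficient traversing in minor-free graphs. In \emph{FOCS}, 2020.

\bibitem[CT24]{CT24} Y.~Chen and Z.~Tan. An $\tilde\Omega(\sqrt{\log|T|})$ lower bound for Steiner point removal. In \emph{SODA}, 2024.

\bibitem[CXKR06]{CXKR06} T.-H.~H. Chan, D.~Xia, G.~Konjevod, and A.~Richa. A tight lower bound for the Steiner point removal problem on trees. In \emph{APPROX--RANDOM}, 2006.

\bibitem[Dav25]{Dav25} J.~Davies. String graphs are quasi-isometric to planar graphs. Preprint, 2025.

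\bibitem[Epp03]{Epp03} D.~Eppstein. Dynamic generators of topologically embedded graphs. In \emph{SODA}, 2003.

\bibitem[ES63]{ES63} P.~Erd\H{o}s and H.~Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe}, 12, 1963.

\bibitem[Fil19]{Fil19} A.~Filtser. Steiner point removal with distortion $O(\log k)$ using the Relaxed-Voronoi algorithm. \emph{SIAM J. Comput.}, 48, 2019.

\bibitem[Fil20]{Fil20} A.~Filtser. Scattering and sparse partitions, and their applications. In \emph{ICALP}, 2020.

\bibitem[GP76]{GP76} F.~W. Gehring and B.~P. Palka. Quasiconformally homogeneous domains. \emph{J. Analyse Math.}, 30, 1976.

\bibitem[GSW25]{GSW25} M.~Gorsky, M.~T. Seweryn, and S.~Wiederrecht. Polynomial bounds for the Graph Minor Structure Theorem. arXiv:2504.02532, 2025.

\bibitem[Gup01]{Gup01} A.~Gupta. Steiner points in tree metrics don't (really) help. In \emph{SODA}, 2001.

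\bibitem[HL22]{HL22} D.~E. Hershkowitz and J.~Li. $O(1)$ Steiner point removal in series-parallel graphs. In \emph{ESA}, 2022.

\bibitem[JW13]{JW13} G.~Joret and D.~R. Wood. Complete graph minors and the graph minor structure theorem. \emph{J. Combin. Theory Ser. B}, 103, 2013. arXiv:1105.3549.

\bibitem[Kos84]{Kos84} A.~V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica}, 4, 1984.

\bibitem[MT01]{MT01} B.~Mohar and C.~Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.

\bibitem[RS03]{RS03} N.~Robertson and P.~D. Seymour. Graph minors. XVI. Excluding a non-planar graph. \emph{J. Combin. Theory Ser. B}, 89, 2003.

\bibitem[Tho84]{Tho84} A.~Thomason. An extremal function for contractions of graphs. \emph{Math. Proc. Cambridge Philos. Soc.}, 95, 1984.

\end{thebibliography}
\end{document}
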